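\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathsf D}
\newcommand{\Lotimes}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\StMod}{StMod}
\DeclareMathOperator{\Qcoh}{Qcoh}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
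\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{The Telescope Conjecture for module categories is false}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the Krause--Solberg telescope conjecture for module categories, and with it the telescope conjecture for stable module categories of self-injective algebras. Counterexamples exist over every field. They include commutative local Gorenstein algebras and the modular group algebras of all large symmetric and alternating groups. Over an algebraically closed field of characteristic $p$, a finite group $G$ is $p$-nilpotent if and only if the telescope conjecture holds for the stable module category of $G^7$. The same method disproves the telescope conjecture for the derived categories of $\PP^4$ over an infinite field and of the sixth Weyl algebra in characteristic zero.
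\end{abstract}

\maketitle

\section{Introduction}

A localizing subcategory of a compactly generated triangulated category $\cT$ is \emph{smashing} if its inclusion has a right adjoint that preserves coproducts. The \emph{telescope conjecture} (TC) for $\cT$ says that every smashing subcategory is generated by compact objects of $\cT$. Throughout this paper, smashing subcategories are not required to be tensor ideals.

For the stable module category $\StMod\Lambda$ of a self-injective artin algebra, Krause and Solberg translated TC into a statement about cotorsion pairs. They conjectured such a statement for all artin algebras \cite[Conjecture 7.9]{KS}. We use its formulation in \cite{AST,SS}. There $\fmod\Lambda$ denotes the modules with a resolution by finitely generated projectives, which over an artin algebra are the finitely generated modules.

\medskip
\noindent\textbf{Telescope Conjecture for Module Categories (TCMC).}
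\emph{If $(\cA,\cB)$ is a hereditary cotorsion pair in $\Mod\Lambda$ and both classes are closed under direct limits, then $\cA=\varinjlim(\cA\cap\fmod\Lambda)$.}
\medskip

By \cite[Corollary 4.6]{AST}, the conclusion is equivalent to the pair being of \emph{finite type}, that is, generated by a set of modules in $\fmod\Lambda$.

\subsection*{Previous results}
\v Saroch and \v S\v tov\'\i\v cek proved that every pair as in TCMC is of countable type \cite[Theorem 3.5]{SS}, and \v Saroch later removed the hereditary hypothesis \cite{Sa}. Finite type is known for tilting cotorsion pairs \cite{BS}, and over noetherian rings when $\cB$ has bounded injective dimension \cite{AST}. \v S\v tov\'\i\v cek proved TCMC for artin algebras with vanishing transfinite radical \cite{Sto}.

For a finite group $G$, Benson, Iyengar and Krause proved that smashing \emph{tensor ideals} of $\StMod kG$ are generated by compact objects \cite[Theorem 11.12]{BIK}. This gives TC for $p$-groups. Stevenson proved TC for singularity categories of local complete intersections \cite{Ste}. TC also holds for the derived categories of commutative noetherian rings \cite{N1}, of hereditary rings \cite{KSto}, and hence of $\PP^1$ (see \cite{KSte}).

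In the negative direction, TC fails for some non-noetherian commutative rings \cite{Ke1} and for spectra \cite{BHLS}. Recently Frolov \cite{F} constructed a smooth dualizable category that is not compactly generated, as a smashing subcategory of the derived category of a skew Laurent ring. He also announced a smooth and proper counterexample to TC, proposed by Efimov. To our knowledge, no counterexample to TCMC, or to TC for the stable category of a self-injective artin algebra, was known.

\subsection*{New results}

\begin{mainthm}\label{A}
Over every field there is a symmetric algebra $\Lambda$ of dimension $184$ such that TC fails for $\StMod\Lambda$. The category $\Mod\Lambda$ has a complete hereditary cotorsion pair, with both classes closed under direct limits, that is not of finite type. Thus TCMC is false.
\end{mainthm}

So ``countable'' cannot be improved to ``finite'' in the theorem of \v Saroch and \v S\v tov\'\i\v cek. The cotorsion pair is written down in Section~\ref{sec:selfinj}. The next two theorems show that the failure also occurs for group algebras and for commutative rings. Each algebra for which they disprove TC is again a counterexample to TCMC.

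\begin{mainthm}\label{B}
Let $k$ be a field of characteristic $p>0$.
\begin{enumerate}
\item If $k$ is algebraically closed, the following are equivalent for a finite group $G$:
\begin{enumerate}
\item $G$ is $p$-nilpotent, that is, it has a normal $p$-complement;
\item TC holds for $\StMod k[G^n]$ for all $n\geq1$;
\item TC holds for $\StMod k[G^n]$ for some $n\geq7$.
\end{enumerate}
\item If $G$ is the symmetric or alternating group of degree $n\geq 12p^2+30p+2$, then TC fails for $\StMod kG$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{C}
Let $(R,\mathfrak n)$ be a finite-dimensional commutative local Gorenstein algebra over a field $k$, with residue field $k$. Suppose that $x,y\in\mathfrak n$ are linearly independent modulo $\mathfrak n^2$ and $x^2=xy=y^2=0$. Then TC fails for the stable module category of the commutative local Gorenstein algebra $R^{\otimes6}\otimes k[\varepsilon]/(\varepsilon^2)$.
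\end{mainthm}

Over any field one may take for $R$ the trivial extension of $k[x,y]/(x,y)^2$ by its dual.

\begin{mainthm}\label{D}
TC fails for the following categories:
\begin{enumerate}
\item $\DD(\Qcoh\PP^n_k)$, for every infinite field $k$ and every $n\geq4$;
\item the derived category of the $n$-th Weyl algebra, over every field of characteristic zero and for every $n\geq6$.
\end{enumerate}
\end{mainthm}

We do not claim that the numerical bounds are optimal. In particular, we do not decide TC for $\PP^2$ or $\PP^3$.

\subsection*{Method}
We construct a poset with fourteen elements in which inverting certain edges forces a relation $a=\alpha a\beta a\gamma$, with $\alpha,\beta,\gamma$ invertible. Every commutative diagram of compact objects of this shape then defines a smashing subcategory. Nakayama's lemma over a noncommutative valuation ring shows, under a simple hypothesis, that this subcategory is not generated by compact objects (Theorem~\ref{thm:obstruction}). The poset embeds in the six-dimensional cube, so suitable diagrams can be made by tensoring six morphisms.

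Playing an idempotent ideal against Nakayama's lemma goes back to Wodzicki and Keller \cite{Ke1}. The link between smashing subcategories and idempotent ideals of morphisms is due to Krause \cite{Kr1}. The relation $ut=t^2u$, and the specialization argument behind Lemma~\ref{lem:V}, appear in Frolov's paper \cite{F}. In Section~\ref{sec:groups} we use the known device of inducing modules supported on a generic line; compare \cite{Be}.

\subsection*{Conventions and standard facts}
Algebras and unadorned tensor products are over a field $k$, which acts centrally on bimodules. Modules are right modules unless stated otherwise. We write $\cT^c$ for the compact objects of $\cT$ and $\Hom^*$ for morphisms of all degrees. For a class $\cS$ of objects, $\Loc(\cS)$ and $\thick(\cS)$ are the localizing and the thick subcategory it generates, and $\cS^\perp=\{Y:\Hom^*(\cS,Y)=0\}$.

Let $\cT$ be compactly generated and let $\cS$ be a set of objects. We use the following facts \cite{N2,Kr2}.
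\begin{itemize}
\item[(F1)] The inclusion of $\Loc(\cS)$ has a right adjoint. The inclusion of $\cS^\perp$ has an exact left adjoint $L$ with kernel $\Loc(\cS)$, and the cone of $X\to LX$ lies in $\Loc(\cS)$. The subcategory $\Loc(\cS)$ is smashing if and only if $\cS^\perp$ is closed under coproducts.
\item[(F2)] If $\cS\subseteq\cT^c$, then $\Loc(\cS)\cap\cT^c=\thick(\cS)$, the category $\cS^\perp$ is compactly generated, and $L\colon\cT\to\cS^\perp$ preserves compact objects.
\end{itemize}
We also use the Krause--Solberg correspondence \cite[Theorem 7.6, Corollary 7.7]{KS}, in the form \cite[Theorem 6.1]{SS}.
\begin{itemize}
\item[(F3)] Let $\Lambda$ be a self-injective artin algebra and let $\cX\subseteq\StMod\Lambda$ be smashing. The preimages of $\cX$ and $\cX^\perp$ in $\Mod\Lambda$ form a complete hereditary cotorsion pair with both classes closed under direct limits. This pair is of finite type if and only if $\cX$ is generated by compact objects.
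\end{itemize}

\section{A valuation ring and a poset}

\begin{lem}\label{lem:V}
There is a local $k$-algebra $V$ which is a domain, in which every finitely generated right ideal is principal, and which contains a nonzero non-unit $t$ and a unit $u$ with
\[ ut=t^2u. \]
\end{lem}

\begin{proof}
Let $\sigma$ be the $k$-endomorphism $t\mapsto t^2$ of $k(t)$. The skew polynomial ring $k(t)[u;\sigma]$ consists of the sums $\sum f_iu^i$, with $uf=\sigma(f)u$. It is a domain, and division with remainder shows that its left ideals are principal. It therefore has a division ring $D$ of left fractions.

Put $E=k[t][u;\sigma]\subseteq D$. Then $tE$ is a two-sided ideal and $E/tE=k[u]$, so $\Sigma=E\setminus tE$ is multiplicatively closed. Multiplying numerator and denominator on the left by a suitable element of $k(t)$ shows that
\begin{equation}\label{eq:fraction}
\text{every element of $D$ is $x^{-1}y$ with $x,y\in E$ not both in $tE$.}
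\end{equation}
Given $r\in E$ and $s\in\Sigma$, write $rs^{-1}=x^{-1}y$ in this way, so that $xr=ys$. If $x\in tE$, then $ys\in tE$ and hence $y\in tE$, a contradiction. Thus $x\in\Sigma$. This is the left Ore condition, so $V=\Sigma^{-1}E$ is a subring of $D$.

The map $E\to k[u]$ extends to a surjection $V\to k(u)$. An element outside its kernel has the form $s^{-1}s'$ with $s,s'\in\Sigma$, and so is a unit. Hence $V$ is local, $u$ is a unit, and $t$ is not. By \eqref{eq:fraction}, for each nonzero $z\in D$ either $z$ or $z^{-1}$ lies in $V$. Taking $z=a^{-1}b$ shows that any two nonzero principal right ideals $aV$ and $bV$ are comparable. So finitely generated right ideals are principal.
\end{proof}

Fix this ring $V$, and let $\kappa$ be its residue field. By the lemma, finitely generated submodules of free $V$-modules are free. Consequently the kernel of a map between finitely generated free modules is finitely generated free. It also follows that finitely presented modules are closed under kernels, cokernels and extensions. So the complexes with finitely presented cohomology in every degree form a thick subcategory $\DD_{\rm fp}(V)$ of the unbounded derived category $\DD(V)$.

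\begin{lem}\label{lem:nakayama}
Let $X\in\DD_{\rm fp}(V)$.
\begin{enumerate}
\item If $X\Lotimes_V\kappa=0$, then $X=0$.
\item If every $H^iX$ is free, the natural maps $H^iX\otimes_V\kappa\to H^i(X\Lotimes_V\kappa)$ are bijective.
\end{enumerate}
\end{lem}

\begin{proof}
Each $H^iX$ has a free resolution of length at most one. Lifting these resolutions to $X$ gives $X\cong\bigoplus_i(H^iX)[-i]$. This proves (2). It also shows that $H^iX\otimes_V\kappa$ is a summand of $H^i(X\Lotimes_V\kappa)$, so (1) follows from Nakayama's lemma.
\end{proof}

Let $P$ be the following family of subsets of $\{1,\dots,6\}$, ordered by inclusion. We write $145$ for $\{1,4,5\}$, and so on.
\[
\begin{array}{ll}
\text{top level:}&12456,\quad1345,\quad23456;\\
\text{middle level:}&12,\quad13,\quad235,\quad145,\quad24,\quad34,\quad56;\\
\text{bottom level:}&1,\quad2,\quad3,\quad5.
\end{array}
\]
Each level is an antichain. There are $23$ covering relations, which we call \emph{edges}. All of them occur in the following table, which labels each edge by an element of $V$.
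\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|l|l}
\text{row}&\text{first path}&\text{second path}\\ \hline
1&1\xrightarrow{1}12\xrightarrow{t^2}12456&1\xrightarrow{t}145\xrightarrow{t}12456\\
2&1\xrightarrow{1}13\xrightarrow{t}1345&1\xrightarrow{t}145\xrightarrow{1}1345\\
3&3\xrightarrow{1}13\xrightarrow{t}1345&3\xrightarrow{t}34\xrightarrow{1}1345\\
4&3\xrightarrow{1}235\xrightarrow{t}23456&3\xrightarrow{t}34\xrightarrow{1}23456\\
5&2\xrightarrow{1}235\xrightarrow{t}23456&2\xrightarrow{t}24\xrightarrow{1}23456\\
6&2\xrightarrow{u}12\xrightarrow{t^2}12456&2\xrightarrow{t}24\xrightarrow{u}12456\\
7&5\xrightarrow{1}235\xrightarrow{t}23456&5\xrightarrow{t}56\xrightarrow{1}23456\\
8&5\xrightarrow{1}145\xrightarrow{t}12456&5\xrightarrow{t}56\xrightarrow{1}12456
\end{array}
\]
The only path of length two not listed is $5\to145\to1345$, and it is the only path between its endpoints.

Put a copy of $V$ at each element of $P$, and let each edge act by left multiplication by its label. The two paths in each row have the same composite; in row $6$ this is the identity $t^2u=ut$. We obtain a functor
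\[ \rho\colon P\longrightarrow\Mod V. \]
Call the eight edges labelled $t$ or $t^2$ \emph{marked}, and the other fifteen \emph{unmarked}.

\begin{lem}\label{lem:relation}
Consider a functor from $P$ to any category which sends the unmarked edges to isomorphisms. Let $a$ be the image of $1\to145$. Then the image of every marked edge has the form $\theta a\theta'$ with $\theta,\theta'$ isomorphisms. Moreover, there are isomorphisms $\alpha,\beta,\gamma$ with
\[ a=\alpha\,a\,\beta\,a\,\gamma . \]
\end{lem}

\begin{proof}
Write $g\sim g'$ if the images of two edges differ by composition with isomorphisms on both sides. In rows $2$--$8$, each path has exactly one marked edge. Rows $2$--$6$ give
\begin{align*}
(1\to145)&\sim(13\to1345)\sim(3\to34)\\
&\sim(235\to23456)\sim(2\to24)\sim(12\to12456).
\end{align*}
Rows $7$ and $8$ give $(235\to23456)\sim(5\to56)\sim(145\to12456)$. This proves the first assertion. Substituting it into row $1$ proves the second.
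\end{proof}

Let $kP$ be the incidence algebra, with multiplication chosen so that left $kP$-modules are covariant functors on $P$. Write $e_v$ for the idempotent at $v\in P$. There are nine comparable pairs between the bottom and top levels, so $\dim kP=14+23+9=46$. We regard $\rho$ as a $kP$--$V$-bimodule.

\begin{defn}
A \emph{test module} for a $k$-algebra $A$ is an $A$--$V$-bimodule $W$, finitely generated and free over $V$, together with a not necessarily unital algebra map $\iota\colon kP\to A$ such that $\iota(1)W\cong\rho$ as $kP$--$V$-bimodules.
\end{defn}

\section{The obstruction}

\begin{thm}\label{thm:obstruction}
Let $W$ be a test module for an algebra $A$. Let $\cT$ be a compactly generated triangulated category, $C$ a compact object, and $A\to\End_\cT(C)$ a ring homomorphism. Suppose there is an exact, coproduct-preserving functor $F\colon\Loc(C)\to\DD(V)$ with isomorphisms of $A$--$V$-bimodules
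\[ H^iF(C)\cong W^{n_i}\qquad(i\in\mathbb Z), \]
where the $n_i$ are finite and not all zero. Then TC fails for $\cT$.

More precisely, let $C_v$ be the summand of $C$ cut out by $\iota(e_v)$, so that $v\mapsto C_v$ is a functor $P\to\cT^c$. Let $\cY$ consist of the objects $Y$ for which $v\mapsto\Hom^*(C_v,Y)$ sends unmarked edges to isomorphisms and marked edges to zero. Then $\cY=\cX^\perp$ for a smashing subcategory $\cX$ that is not generated by compact objects.
\end{thm}

\begin{proof}
The summands $C_v$ exist because idempotents split in $\cT$. By hypothesis, the functor $v\mapsto H^iF(C_v)$ is isomorphic to $\rho^{n_i}$.

\emph{Step 1: construction of $\cX$.}
Let $\cS\subseteq\cT^c$ consist of the cones of the fifteen maps given by the unmarked edges, and let $L\colon\cT\to\cS^\perp$ be as in (F1). The objects $LC_v$ lie in $\Loc(C)$, and $v\mapsto LC_v$ inverts the unmarked edges. By Lemma~\ref{lem:relation}, the map $a\colon LC_1\to LC_{145}$ satisfies $a=\alpha a\beta a\gamma$ with $\alpha,\beta,\gamma$ invertible. Put
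\[ f=\beta a\gamma\in\End(LC_1),\qquad\text{so that}\qquad a=\alpha af . \]
Let $\Theta$ be the mapping telescope of $f$. It is defined by a triangle
\begin{equation}\label{eq:tel}
\coprod_{n\geq0}LC_1\xrightarrow{\ 1-s\ }\coprod_{n\geq0}LC_1\longrightarrow\Theta\longrightarrow\Bigl(\coprod_{n\geq0}LC_1\Bigr)[1],
\end{equation}
where $s$ maps the $n$-th summand to the next one by $f$. The maps $g_n=\alpha^na$ satisfy $g_{n+1}f=g_n$, so together they factor through $\Theta$. In particular,
\begin{equation}\label{eq:factor}
a=g_0\text{ factors through }\Theta .
\end{equation}
Define $\cX=\Loc(\cS\cup\{\Theta\})$. This is a subcategory of $\Loc(C)$.

\emph{Step 2: $\cX$ is smashing.}
An object $Y$ lies in $\cS^\perp$ if and only if $v\mapsto\Hom^*(C_v,Y)$ inverts the unmarked edges. For such $Y$ we have $\Hom^*(C_v,Y)=\Hom^*(LC_v,Y)$, naturally in $v$.

Let $Y\in\cS^\perp$. If $\Hom^*(\Theta,Y)=0$, then $\Hom^*(a,Y)=0$ by \eqref{eq:factor}. Conversely, suppose $\Hom^*(a,Y)=0$. Then $\Hom^*(f,Y)=0$, so $\Hom^*(1-s,Y)$ is the identity and $\Hom^*(\Theta,Y)=0$. By the first assertion of Lemma~\ref{lem:relation}, we conclude that $\cX^\perp=\cY$. The class $\cY$ is closed under coproducts because the $C_v$ are compact. Hence $\cX$ is smashing by (F1).

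\emph{Step 3: $F$ does not vanish on $\cX$.}
The functor $\rho$ inverts the unmarked edges, so $F$ kills $\cS$ and hence $\Loc(\cS)$. Thus $F(LC_v)\cong F(C_v)$, naturally in $v$. It follows that $H^iF(a)$ is left multiplication by $t$ on $V^{n_i}$. This map is nonzero for some $i$. So $F(\Theta)\neq0$ by \eqref{eq:factor}.

\emph{Step 4: $F$ vanishes on $\cX\cap\cT^c$.}
Put $\bar F=F(-)\Lotimes_V\kappa$. Since $t$ maps to zero in $\kappa$, Lemma~\ref{lem:nakayama}(2) gives $H^*\bar F(a)=0$, and hence $H^*\bar F(f)=0$. Applying $\bar F$ to \eqref{eq:tel} gives $\bar F(\Theta)=0$. Therefore $\bar F$ vanishes on all of $\cX$.

Now let $X\in\cX\cap\cT^c$. By (F2), $X$ lies in $\thick(C)$, so $F(X)\in\DD_{\rm fp}(V)$. Since $\bar F(X)=0$, Lemma~\ref{lem:nakayama}(1) gives $F(X)=0$.

By Step 4, $F$ vanishes on $\Loc(\cX\cap\cT^c)$. By Step 3, this subcategory is not $\cX$.
\end{proof}

For example, taking $C=A$ and $F=-\Lotimes_AW$ shows that TC fails for $\DD(A)$ whenever $A$ has a test module. This applies to $A=kP$.

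\section{Test modules from six arrows}

Let $T$ be the path algebra of the quiver $0\to1$, with basis $e_0$, $e_1$, $z=e_1ze_0$. Then $T^{\otimes6}$ is the incidence algebra of the poset of all subsets of $\{1,\dots,6\}$. It contains $kP$ as a non-unital subalgebra.

\begin{lem}\label{lem:cube}
The algebra $T^{\otimes6}$ has a test module $\tilde\rho$.
\end{lem}

\begin{proof}
Take the right Kan extension of $\rho$:
\[ \tilde\rho(v)=\varprojlim_{w\in P,\ w\supseteq v}\rho(w)\qquad\text{for }v\subseteq\{1,\dots,6\}. \]
This functor restricts to $\rho$ on $P$. Each of its values is the kernel of a map between finitely generated free $V$-modules, and so is finitely generated free.
\end{proof}

\begin{defn}
An algebra $A$ \emph{has an arrow} if there are a not necessarily unital algebra map $j\colon T\to A$ and an $A$--$T$-bimodule $B$, finitely generated and projective over $T$, such that $j(1)B\cong T$ as $T$--$T$-bimodules.
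\end{defn}

\begin{prop}\label{prop:six}
If each of $A_1,\dots,A_6$ has an arrow, then $A_1\otimes\dots\otimes A_6$ has a test module.
\end{prop}

\begin{proof}
Let $(j_i,B_i)$ be the given data. Put $j=j_1\otimes\dots\otimes j_6$ and
\[ W=(B_1\otimes\dots\otimes B_6)\otimes_{T^{\otimes6}}\tilde\rho . \]
As a $V$-module, $W$ is a summand of a finite sum of copies of $\tilde\rho$, so it is finitely generated free. Also $j(1)W\cong\tilde\rho$. Take for $\iota$ the restriction of $j$ to $kP$.
\end{proof}

\begin{lem}\label{lem:arrows}
Each of the following algebras has an arrow.
\begin{enumerate}
\item A finite-dimensional algebra whose simple modules are absolutely simple, and which has a block with two non-isomorphic simple modules.
\item The algebra $kH$, where $k$ is a splitting field of characteristic $p$ for a finite group $H$ that is not $p$-nilpotent.
\item The group algebra of the infinite dihedral group, if $\operatorname{char}k\neq2$.
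\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $A$ has orthogonal idempotents $f_0,f_1$, an element $x\in f_1Af_0$, and finite-dimensional left modules $U'\subseteq U$ such that
\begin{equation}\label{eq:arrow}
f_0U'=0,\qquad f_0U=kb,\qquad f_1U'=f_1U=k\,xb\neq0
\end{equation}
for some $b\in U$. Let $j$ send $e_0,e_1,z$ to $f_0,f_1,x$. Put $B=U\oplus U'$, with $Be_0=U$ and $Be_1=U'$, and let right multiplication by $z$ be the inclusion $U'\to U$. This map is injective, so $B$ is projective over $T$. The assignment
\[ e_0\mapsto(b,0),\qquad z\mapsto(xb,0),\qquad e_1\mapsto(0,xb) \]
is a bimodule isomorphism $T\to j(1)B$. It therefore suffices to find data satisfying \eqref{eq:arrow}.

(1) The Ext quiver of a block is connected. So there is a non-split extension $U$ of a simple left module $U/U'$ by a non-isomorphic simple module $U'$. Choose orthogonal primitive idempotents $f_0$ and $f_1$ belonging to $U/U'$ and $U'$, respectively. Then $f_0U'=0$, and the spaces $f_0U=kb$ and $f_1U'=f_1U$ are one-dimensional. Since the extension does not split, $b$ generates $U$. Hence $xb\neq0$ for some $x\in f_1Af_0$.

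(2) By a theorem of Brauer, the principal block of $kH$ has only one simple module if and only if $H$ is $p$-nilpotent \cite[Corollary 6.13]{Na}. Apply (1).

(3) Let the generating involutions $s,s'$ act on $U=kb\oplus kb'$ by $sb=b$, $s'b=b+b'$ and $sb'=s'b'=-b'$. Take $U'=kb'$, $f_0=(1+s)/2$, $f_1=(1-s)/2$ and $x=f_1s'f_0$.
\end{proof}

\section{Self-injective algebras}\label{sec:selfinj}

Let $\Lambda$ be a finite-dimensional self-injective algebra. The category $\StMod\Lambda$ is compactly generated, and finitely generated modules are compact in it. Taking complete projective resolutions, $M\mapsto\mathbf cM$, is an exact equivalence onto the homotopy category of acyclic complexes of projective modules. Coproducts in that category are direct sums of complexes. Hence every $\Lambda$--$V$-bimodule $W'$ gives an exact, coproduct-preserving functor
\begin{equation}\label{eq:tate}
\StMod\Lambda\longrightarrow\DD(V),\qquad M\longmapsto\mathbf cM\otimes_\Lambda W'.
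\end{equation}
We also use the following observation.
\begin{itemize}
\item[$(*)$] If $N$ is finitely generated and not projective, then $\mathbf cN\otimes_\Lambda(\Lambda/\operatorname{rad}\Lambda)$ has nonzero cohomology, finite-dimensional in each degree.
\end{itemize}
Indeed, for a minimal complete resolution this complex is nonzero, has finite-dimensional terms, and has zero differential.

\begin{prop}\label{prop:stable}
Let $A$ and $A'$ be finite-dimensional self-injective algebras. If $A$ has a test module and $A'$ is not semisimple, then TC fails for $\StMod(A\otimes A')$.
\end{prop}

\begin{proof}
The algebra $A\otimes A'$ is self-injective. Let $W$ be a test module for $A$, let $N$ be a finitely generated non-projective $A'$-module, and put $S=A'/\operatorname{rad}A'$. The algebra $A$ acts by left multiplication on the compact object $C=A\otimes N$, and $A\otimes\mathbf cN$ is a complete resolution of $C$. Let $F$ be the functor \eqref{eq:tate} for $W'=W\otimes S$. Then
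\[ F(C)=W\otimes(\mathbf cN\otimes_{A'}S), \]
with $A$ acting on the first factor. By $(*)$, Theorem~\ref{thm:obstruction} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $A=kP\ltimes\Hom_k(kP,k)$ be the trivial extension, a symmetric algebra of dimension $92$. The inclusion $kP\to A$ is split by the projection $A\to kP$. So $\rho$, viewed as an $A$-module through this projection, is a test module. The algebra
\[ \Lambda=A\otimes k[\varepsilon]/(\varepsilon^2) \]
is symmetric of dimension $184$. Apply Proposition~\ref{prop:stable} and (F3).
\end{proof}

Here is the resulting cotorsion pair $(\cA,\cB)$, for the choice $N=k$. For a $\Lambda$-module $M$, let $H(M)=\ker\varepsilon/\operatorname{im}\varepsilon$. In each degree, the stable morphisms from $C_v=e_vA\otimes k$ to $M$ form the space $H(M)e_v$. An edge $v\to w$ acts by right multiplication $H(M)e_w\to H(M)e_v$. Thus
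\[
\cB=\{M:\text{on $H(M)$, unmarked edges act bijectively and marked edges act as zero}\},
\]
and $\cA=\{X:\Ext^1_\Lambda(X,\cB)=0\}$.

\section{Finite groups}\label{sec:groups}

In this section $k$ has characteristic $p>0$.

\begin{proof}[Proof of Theorem~\ref{B}(1)]
(a)$\Rightarrow$(b). The group $G^n$ is $p$-nilpotent, so all its blocks are nilpotent. Each is therefore Morita equivalent to the group algebra of a $p$-group \cite{Pu}. The stable category of a $p$-group is generated by the trivial module, so all its localizing subcategories are tensor ideals, and TC holds by \cite[Theorem 11.12]{BIK}. Localizing subcategories are closed under summands, so TC passes to finite products of categories.

(b)$\Rightarrow$(c) is clear.

(c)$\Rightarrow$(a). Suppose $G$ is not $p$-nilpotent. By Lemma~\ref{lem:arrows}(2) and Proposition~\ref{prop:six}, $k[G^6]$ has a test module. Also $p$ divides $|G|$, so $k[G^{n-6}]$ is not semisimple for $n\geq7$. By Proposition~\ref{prop:stable}, TC fails for $\StMod k[G^n]$.
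\end{proof}

For groups that are not direct products we use a $p$-local criterion.

\begin{thm}\label{thm:local}
Let $Q\neq1$ be an elementary abelian $p$-subgroup of a finite group $G$, and let $H\leq C_G(Q)$. Suppose that some homomorphism $\pi\colon N_G(Q)\to H$ is trivial on $Q$ and is the identity on $H$. If $kH$ has a test module, then TC fails for $\StMod kG$.
\end{thm}

\begin{proof}
We first construct a finite-dimensional $kQ$-module $N$ which is not projective but is free over every proper subgroup. Let $g_1,\dots,g_r$ be a basis of $Q$. Choose a finite extension $K/k$ containing elements $\lambda_1,\dots,\lambda_r$ that are linearly independent over $\FF_p$. Put
\[ \zeta=\sum_i\lambda_i(g_i-1),\qquad N=KQ/(\zeta). \]
Then $\dim_KN=p^{r-1}$. The sum of all elements of $Q$ spans the socle of $KQ$, so it lies in $(\zeta)$ and annihilates $N$. Hence $N$ is not projective over $kQ$.

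Let $Q'<Q$ be a maximal subgroup, and identify $\operatorname{rad}KQ/\operatorname{rad}^2KQ$ with $K\otimes_{\FF_p}Q$. By the choice of the $\lambda_i$, the class of $\zeta$ is not in the hyperplane $K\otimes_{\FF_p}Q'$. So the map of local algebras $KQ'\to N$ is surjective, and it is bijective by a dimension count. Thus $N$ is free over $kQ'$, as required.

Write $G_0=N_G(Q)$ and $C_0=N\otimes_{kQ}kG_0$. Since $H$ centralizes $Q$, the formula $h(n\otimes g)=n\otimes hg$ defines a homomorphism $kH\to\End(C_0)$. Let $W$ be a test module for $kH$, made into a left $kG_0$-module through $\pi$. The associated functor \eqref{eq:tate}, which we call $F_0$, satisfies
\[ F_0(C_0)=\mathbf cN\otimes_{kQ}W=(\mathbf cN\otimes_{kQ}k)\otimes W . \]
Here $H$ acts on the factor $W$ in the original way. By $(*)$, the cohomology of $F_0(C_0)$ has the form required in Theorem~\ref{thm:obstruction}.

Let $C=N\otimes_{kQ}kG$ be the module induced from $C_0$. By Mackey's formula, the inclusion $C_0\to C$ splits over $Q$. Its cokernel is a sum of modules induced from the restrictions of $N^g$ to $Q^g\cap Q$, with $g\notin G_0$. These intersections are proper subgroups of $Q^g$, so the cokernel is projective over $kQ$. By Frobenius reciprocity, induction therefore gives an isomorphism of graded stable endomorphisms
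\[
\underline{\Hom}^*_{kG_0}(C_0,C_0)=\underline{\Hom}^*_{kQ}(N,C_0)
\xrightarrow{\ \sim\ }\underline{\Hom}^*_{kQ}(N,C)=\underline{\Hom}^*_{kG}(C,C).
\]
Induction is exact and preserves coproducts, and $C_0$ and $C$ are compact. By d\'evissage, it restricts to an equivalence $\Loc(C_0)\to\Loc(C)$. Compose the inverse of this equivalence with $F_0$ and apply Theorem~\ref{thm:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}(2)]
Put $m_i=2p+2(i-1)$ for $1\leq i\leq6$. Since $p\sum m_i=12p^2+30p$, we can choose six disjoint subsets $\Omega_i\cong\FF_p\times\{1,\dots,m_i\}$ of $\{1,\dots,n\}$ and two further points. Let $c_i$ add $1$ to the first coordinate on $\Omega_i$ and fix all other points. It is an even permutation because $m_i$ is even. Put $Q=\langle c_1,\dots,c_6\rangle$.

Let $H=\prod_iS_{m_i}$ act on the second coordinates. Whenever the resulting permutation is odd, multiply it by the transposition of the two further points. This embeds $H$ in the alternating group, and $H$ centralizes $Q$.

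The group $N_G(Q)$ permutes the nontrivial $Q$-orbits. Two of these orbits have the same pointwise stabilizer in $Q$ exactly when they lie in the same $\Omega_i$. So $N_G(Q)$ permutes the sets $\Omega_i$, and it preserves each of them because their sizes differ. Its action on the orbits thus defines $\pi\colon N_G(Q)\to H$, which is trivial on $Q$ and the identity on $H$.

No $S_{m_i}$ is $p$-nilpotent: it contains the alternating group of degree $4$ if $p=2$, and a dihedral group of order $2p$ if $p$ is odd. Every field is a splitting field for symmetric groups. So $kH$ has a test module by Lemma~\ref{lem:arrows}(2) and Proposition~\ref{prop:six}. Apply Theorem~\ref{thm:local}.
\end{proof}

\section{Commutative Gorenstein algebras}

A local algebra has no nontrivial idempotents, and so has no arrow. We replace the bimodule in the definition of an arrow by a complex.

\begin{proof}[Proof of Theorem~\ref{C}]
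There are two $k$-algebra maps $R\to k[\delta]/(\delta^2)$, sending $(x,y)$ to $(\delta,0)$ and to $(0,\delta)$. Let $M_0$ and $M_1$ be the resulting two-dimensional $R$-modules. Let $c\colon M_0\to M_1$ be the $R$-linear map with $c(1)=\delta$ and $c(\delta)=0$. Then $T$ acts on $M=M_0\oplus M_1$ by $R$-endomorphisms, with $z$ acting as $c$.

\emph{Step 1: a complex $J$ with $M\otimes_RJ\simeq T$.}
Let $U=(e_0T)^{(\mathbb N)}\oplus(e_1T)^{(\mathbb N)}$, a right $T$-module. Write its elements as $(a,b)$, with $a=(a_0,a_1,\dots)$ and $b=(b_0,b_1,\dots)$. For $i\in\mathbb Z$, let $\xi_i$ and $\eta_i$ be the identity of $U$, with two exceptions:
\[
\xi_0(a,b)=\bigl((a_1,a_2,\dots),\,b\bigr),\qquad
\eta_{-1}(a,b)=\bigl(a,\,(-za_0,b_0,b_1,\dots)\bigr).
\]
The map $\xi_0$ is a split epimorphism whose kernel is the first copy of $e_0T$. The map $\eta_{-1}$ is a split monomorphism, and $(a,b)\mapsto za_0+b_0$ identifies its cokernel with $e_1T$. Define a complex $J$ of $R$--$T$-bimodules by
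\[ J^i=R\otimes U,\qquad d^i=x\otimes\xi_i+y\otimes\eta_i . \]
We have $d^{i+1}d^i=0$ because $(x,y)^2=0$.

As a complex of right $T$-modules, $M_0\otimes_RJ$ is the direct sum of the two-term complexes $\xi_i\colon U\to\delta U$, placed in degrees $i$ and $i+1$. Hence the inclusion of $\ker\xi_0$ is a homotopy equivalence $e_0T\to M_0\otimes_RJ$. In the same way, the projection onto $\operatorname{coker}\eta_{-1}$ is a homotopy equivalence $M_1\otimes_RJ\to e_1T$. Both $e_0T$ and $e_1T$ sit in degree zero. The composite
\[ e_0T\longrightarrow M_0\otimes_RJ\xrightarrow{\ c\otimes1\ }M_1\otimes_RJ\longrightarrow e_1T \]
is left multiplication by $z$. So $M\otimes_RJ\cong T$ in the homotopy category of right $T$-modules, compatibly with the left actions of $T$.

\emph{Step 2: the sixth tensor power.}
Put
\[ R'=R^{\otimes6},\qquad C=M^{\otimes6},\qquad J'=J^{\otimes6}\otimes_{T^{\otimes6}}\tilde\rho, \]
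where total complexes are formed with direct sums. Then $J'$ is a complex of $R'$--$V$-bimodules whose terms are free over $R'$. Tensor products preserve homotopies. So by Step 1, the cohomology of $C\otimes_{R'}J'$ is the $T^{\otimes6}$--$V$-bimodule $\tilde\rho$, concentrated in degree zero.

\emph{Step 3: the functor.}
Let $\Lambda=R'[\varepsilon]/(\varepsilon^2)$. For a $\Lambda$-module $X$, let $X^\bullet$ be the complex of $R'$-modules with $X$ in every degree and differential $\varepsilon$. The functor
\[ X\longmapsto X^\bullet\otimes_{R'}J' \]
from $\Lambda$-modules to complexes of $V$-modules is exact and preserves direct sums. If $X$ is projective, then $X^\bullet$ is contractible, and so is $X^\bullet\otimes_{R'}J'$. We therefore obtain an exact, coproduct-preserving functor $F\colon\StMod\Lambda\to\DD(V)$.

Regard $C$ as a $\Lambda$-module on which $\varepsilon$ acts as zero. Then $F(C)=\bigoplus_{i\in\mathbb Z}(C\otimes_{R'}J')[i]$, so $H^iF(C)\cong\tilde\rho$ for every $i$. Theorem~\ref{thm:obstruction} applies with $A=T^{\otimes6}$.
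\end{proof}

\section{Projective spaces and Weyl algebras}

We need the following standard observation.

\begin{lem}\label{lem:quotient}
If TC holds for $\cT$ and $\cS$ is a set of compact objects, then TC holds for $\cS^\perp$.
\end{lem}

\begin{proof}
Let $\cX$ be smashing in $\cS^\perp$, with right orthogonal $\cY\subseteq\cS^\perp$. The inclusion $\cY\to\cT$ has a left adjoint and preserves coproducts. So $\cY$ is the right orthogonal of a smashing subcategory of $\cT$, and $\cY=\mathcal D^\perp$ for some set $\mathcal D\subseteq\cT^c$. Inside $\cS^\perp$, the class $\cY$ is then the right orthogonal of the set $L\mathcal D$, whose objects are compact by (F2). Hence $\cX=\Loc(L\mathcal D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}(1)]
The idea is to tensor quasi-coherent sheaves with a Zariski local system on a union of linear subspaces.

By Lemma~\ref{lem:arrows} and Proposition~\ref{prop:six}, there is a finitely presented group $\Gamma$ such that $k\Gamma$ has a test module $W$. One can take the sixth power of the infinite dihedral group, or of $S_4$ in characteristic $2$. Choose a finite connected simplicial complex $\Delta$ of dimension two with fundamental group $\Gamma$, and fix a simplex $\sigma_0$.

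Regard the nonempty simplices as a category, with a morphism $\sigma\to\tau$ when $\sigma\supseteq\tau$. Inverting all its morphisms gives a connected groupoid with vertex group $\Gamma$. So there is a functor $\sigma\mapsto W_\sigma$ to $V$-modules which sends every morphism to an isomorphism and whose monodromy representation on $W_{\sigma_0}$ is $W$.

\emph{Step 1: an arrangement.}
Since $k$ is infinite, we can place the vertices of $\Delta$ at distinct rational points of a rational normal curve in a linear subspace $\PP^4\subseteq\PP^n$. Any five of these points are linearly independent. Let $Z_\sigma$ be the linear span of the vertices of $\sigma$, with $Z_\varnothing=\varnothing$. Then
\begin{equation}\label{eq:meet}
Z_\sigma\cap Z_\tau=Z_{\sigma\cap\tau}\qquad\text{whenever }|\sigma\cup\tau|\leq5 .
\end{equation}
In the one remaining case, $\sigma$ and $\tau$ are disjoint triangles and their planes meet in a single point. Call such points \emph{extra}. An extra point lies on no $Z_\nu$ with $\dim\nu\leq1$, because two applications of \eqref{eq:meet} give $Z_\nu\cap Z_\sigma\cap Z_\tau=Z_{\nu\cap\sigma\cap\tau}=\varnothing$.

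Let $\Pi$ be the finite set consisting of the subspaces $Z_\sigma$, for nonempty simplices $\sigma$, and the extra points. It is closed under nonempty intersections. Put $W_{Z_\sigma}=W_\sigma$. For an extra point $q$, put $W_q=W$ and choose an arbitrary $V$-linear isomorphism $W_\sigma\to W_q$ for each plane $Z_\sigma$ containing $q$. These planes are maximal in $\Pi$, and no other member of $\Pi$ properly contains $q$, so there is no compatibility to check. We obtain isomorphisms $W_Z\to W_{Z'}$ for $Z\supseteq Z'$ in $\Pi$, compatible with composition.

\emph{Step 2: the functor.}
For $Z\in\Pi$, let $\underline W_Z$ be the constant Zariski sheaf on $Z$ with value $W_Z$, pushed forward to $\PP^n$. Form the finite limit of sheaves of $V$-modules
\[ \mathcal L=\varprojlim_{Z\in\Pi}\underline W_Z . \]
Its stalk at a point $q$ is the limit of the $W_Z$ with $q\in Z$. If there are such $Z$, there is a smallest one, and all the transition maps are isomorphisms. So each projection $\mathcal L\to\underline W_Z$ becomes an isomorphism when restricted to $Z$. Define
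\[
F\colon\DD(\Qcoh\PP^n)\longrightarrow\DD(V),\qquad
F(X)=\mathbf R\Gamma(\PP^n_{\rm Zar},\,X\otimes_k\mathcal L).
\]
This functor is exact and $k$-linear. It preserves coproducts, because sheaf cohomology on a finite-dimensional noetherian space has finite cohomological dimension and commutes with direct sums. Writing $\cO_\sigma=\cO_{Z_\sigma}$, we get
\begin{equation}\label{eq:values}
F(\cO_\sigma)=\mathbf R\Gamma(Z_\sigma,\cO_{Z_\sigma})\otimes W_\sigma=W_\sigma .
\end{equation}
Under this identification, the restriction $\cO_\sigma\to\cO_\tau$ induces the given isomorphism $W_\sigma\to W_\tau$.

\emph{Step 3: conclusion.}
Let $\cS$ be the set of cones of these restriction maps, and let $L$ be as in (F1). The sheaves $\cO_\sigma$ are compact, and so are the objects of $\cS$. The functor $\sigma\mapsto L\cO_\sigma$ inverts all morphisms. So $k\Gamma$ acts on $C=L\cO_{\sigma_0}$, which is compact in $\cS^\perp$. Since $F$ kills $\Loc(\cS)$, formula \eqref{eq:values} identifies $F(C)$ with the $k\Gamma$--$V$-bimodule $W$ in degree zero.

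Coproducts in $\cS^\perp$ agree with those in $\DD(\Qcoh\PP^n)$. Hence Theorem~\ref{thm:obstruction} shows that TC fails for $\cS^\perp$. By Lemma~\ref{lem:quotient}, it fails for $\DD(\Qcoh\PP^n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}(2)]
Let $\mathbb A=k\langle q,\partial\rangle/(\partial q-q\partial-1)$, so that the $n$-th Weyl algebra is $\mathbb A^{\otimes n}$. Let $K_0$ and $K_1$ be the complexes $\mathbb A\to\mathbb A$ in degrees $-1,0$ given by left multiplication by $\partial$ and by $q$. They resolve $\mathbb A/\partial\mathbb A$ and $\mathbb A/q\mathbb A$.

On $\mathbb A/\partial\mathbb A\cong k[q]$, right multiplication by $\partial$ is $-d/dq$, which is surjective with kernel $k$. Right multiplication by $q$ is injective with cokernel $k$. The symmetric statements hold for $\mathbb A/q\mathbb A$. Hence $\Hom^*(K_i,K_i)$ is $k$ in degree $0$, and $\Hom^*(K_i,K_{1-i})$ is $k$ in degree $1$.

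The dg endomorphism algebra of $K_0\oplus K_1$ is concentrated in degrees $-1,0,1$. Choose $1$-cocycles $z\colon K_0\to K_1$ and $z'\colon K_1\to K_0$ representing the nonzero classes. Their products vanish for degree reasons. Together with the two idempotents, they therefore span a dg subalgebra with zero differential whose inclusion is a quasi-isomorphism.

Now put $K=K_0\oplus K_1[1]$. This shift places $z$ in degree $0$ and $z'$ in degree $2$. So the dg endomorphism algebra of $K$ is quasi-isomorphic to a graded algebra $\mathcal H=T\oplus kz'$ with degree-zero part $T$. The dg endomorphism algebra of the perfect complex
\[ C=K^{\otimes6}\otimes K_0^{\otimes(n-6)} \]
over $\mathbb A^{\otimes n}$ is then quasi-isomorphic to $\mathcal H^{\otimes6}$, and $\End(C)=T^{\otimes6}$.

By Keller's Morita theorem \cite{Ke2}, there is an exact equivalence $\Loc(C)\simeq\DD(\mathcal H^{\otimes6})$ sending $C$ to $\mathcal H^{\otimes6}$. Let $\mathcal H^{\otimes6}$ act on $\tilde\rho$ through its projection onto the degree-zero part $T^{\otimes6}$. Composing the equivalence with $-\Lotimes_{\mathcal H^{\otimes6}}\tilde\rho$ gives an exact, coproduct-preserving functor $F$ with $F(C)=\tilde\rho$. Theorem~\ref{thm:obstruction} applies.
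\end{proof}

\end{document}
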